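\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\last}{\mathrm{last}}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bs}{\boldsymbol{s}}
\DeclareMathOperator*{\Ex}{\mathbf{E}}
\DeclareMathOperator*{\Prx}{\mathbf{Pr}}

\begin{document}

\title{Deterministic search and counting for oblivious\\ read-$k$ branching programs in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

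\begin{abstract}
We study two derandomization problems for branching programs that may read each input bit several times: estimating the acceptance probability to within $\pm\eps$, and finding an accepted input when at least an $\eps$ fraction of inputs are accepted. For every fixed $k$ we solve both problems deterministically in time
\[
\poly(n,W,1/\eps)
\]
for $n$-variable oblivious read-$k$ programs of width $W$, whatever the order of the reads. Enumerating the seeds of the pseudorandom generator of Gurjar and Volk takes time $2^{\tilde O(\sqrt n)}$ already for $k=2$. As a consequence we obtain polynomial-time algorithms for read-$k$ formulas of any depth over the full binary basis. For read-$k$ programs of size $S$ that are not oblivious we obtain time $(S^{n^\delta}/\eps)^{O(1)}$, for every fixed $k$ and every $\delta>0$. Both results come from a general reduction which turns a counting problem into polynomially many counting problems with one read fewer.
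\end{abstract}

\section{Introduction}

A central aim of unconditional derandomization is to replace random sampling by a deterministic algorithm that is only polynomially slower. The two basic tasks are to estimate the fraction of inputs that satisfy a given Boolean function, and to find a satisfying input when that fraction is large. Servedio and Tan \cite{ST17} drew attention to how few classes of functions admit such a \emph{full derandomization}. They came close to one for the CNF search problem, with running time $n^{\tilde O(\log\log n)^2}$ for polynomial-size formulas of density at least $1/\polylog(n)$. Their algorithm uses approximate counting to choose among partial assignments. It thus exploits the description of its input, which a pseudorandom generator ignores, and they suggested that this approach should have further uses.

The classical example of a full derandomization is the class of read-once branching programs. The acceptance probability of such a program can be computed by multiplying stochastic matrices, which is why $\mathsf{BPL}\subseteq\mathsf{P}$. This argument fails as soon as the program may look at a bit a second time, because its future then depends on the bits it has seen and not only on its state.

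\paragraph{The question we consider.}
A branching program is \emph{read-$k$} if no variable appears more than $k$ times on any path. It is \emph{oblivious} if the sequence of variables that it reads does not depend on the input.

\begin{quote}
\emph{Input:} A read-$k$ branching program $B$ over $\zo^n$, and an accuracy $0<\eps\le 1/2$.

\emph{Counting:} Estimate $\Prx[B(\bx)=1]$ to within $\pm\eps$, for uniform $\bx$.

\emph{Search:} Given that $\Prx[B(\bx)=1]\ge\eps$, output some $x$ with $B(x)=1$.
\end{quote}

Sampling solves both problems in polynomial time. Can this be done deterministically, even for oblivious programs with $k=2$?

Additive error is the appropriate goal. Given a 3-CNF, replace each occurrence of a variable by a fresh copy. A first pass over the copies can check the clauses, and a second pass, in a different order, can check that copies of the same variable agree. So for oblivious read-twice programs of constant width, satisfiability is already $\mathsf{NP}$-hard and exact counting is $\#\mathsf{P}$-hard.

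\subsection{Prior results and related work}

\paragraph{Pseudorandom generators for oblivious programs.}
For $k=1$ and polynomial width there are generators with polylogarithmic seed length \cite{Nis92,INW94}, even when the order of the variables is unknown \cite{FK18}. The generator of \cite{INW94} also handles repeated reads if they can be made by a Turing machine head that visits each cell a bounded number of times. General read-twice sequences are not of this form \cite{GV20}.

For arbitrary read sequences, Bogdanov, Papakonstantinou and Wan \cite{BPW12} obtained seed length $(1-\Omega(1))n$. Gurjar and Volk \cite{GV20} obtained seed length $\tilde O(n^{1-1/2^{k-1}})$ when the sequence is known, and $O(n/\log\log n)$ for programs of linear length. See \cite{CHW26} for recent work on read-$k$ probabilistic Turing machines and for references to later work on generators. Enumerating seeds gives polynomial time only if the seed length is logarithmic, and to our knowledge no such generator is known for polynomial width even when $k=1$.

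\paragraph{Non-oblivious programs.}
Exponential lower bounds for general read-$k$ programs go back to Okol'nishnikova \cite{Oko91} and to Borodin, Razborov and Smolensky \cite{BRS93}. Much less is known about algorithms. The generator of Impagliazzo, Meka and Zuckerman \cite{IMZ12} has seed length $S^{1/2+o(1)}$ for programs of size $S$, which gives nothing once $S\ge n^2$. Satisfiability of polynomial-size read-$k$ programs can be decided in time $2^{(1-c_k)n}$ for a constant $c_k>0$ \cite{NST17}. We are not aware of an earlier $2^{o(n)}$-time deterministic algorithm for our problems on programs of arbitrary polynomial size, even for $k=2$.

\paragraph{Algorithms that inspect their input.}
Algorithms that use the description of the function have outperformed the best generators before. Examples are counting for knapsack constraints \cite{GKM+11} and for DNF formulas \cite{GMR13}, and the search algorithm of \cite{ST17}. Our algorithms are of this kind.

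\subsection{Our main results and approach}

We give a full derandomization of oblivious read-$k$ programs for every fixed $k$.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given an oblivious read-$k$ branching program of width $W$ over $\zo^n$ and an accuracy $\eps$, solves the counting and search problems in time
\[
\left(\frac{nW^k}{\eps}\right)^{O(2^k)}.
\]
\end{theorem}

In particular, consider a randomized logarithmic-space algorithm with random access to its coins. If it consults each coin a bounded number of times, in an order that depends only on its input, then it can be simulated in $\mathsf{P}$. The theorem also applies to several other models.

\begin{corollary}\label{cor:apps}
The counting and search problems can be solved deterministically
\begin{enumerate}
\item in time $(n/\eps)^{2^{O(k)}}$ for formulas of any depth, with arbitrary two-input gates, in which each variable occurs at most $k$ times;
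\item in time $(nW/\eps)^{2^{O(k)}}$ for any Boolean function of $k$ oblivious read-once programs of width $W$, each with its own variable order;
\item in time $2^{O(T/\log n)}\cdot(nW/\eps)^{O(\sqrt n\log n)}$ for oblivious programs of length $T$ and width $W$.
\end{enumerate}
\end{corollary}

For polynomial $W$ and $1/\eps$, the last bound is $2^{o(n)}$ whenever $T=o(n\log n)$. Our second theorem removes the assumption of obliviousness.

\begin{theorem}\label{thm:general}
For every $k\ge1$ and $\delta>0$ there are a constant $C$ and a deterministic algorithm which, given a read-$k$ branching program of size $S$ over $\zo^n$ and an accuracy $\eps$, solves the counting and search problems in time
\[
\left(\frac{S^{\,n^\delta}}{\eps}\right)^{C}.
\]
\end{theorem}

\paragraph{What we do not prove.}
We do not give a $\poly(n,M,1/\eps)$-time search algorithm for all $M$-clause CNFs. Corollary~\ref{cor:apps}(2) gives one when the CNF is presented as a conjunction of constantly many parts, each with a variable order in which only $O(\log n)$ of its clauses straddle any position. We also do not obtain polynomial time for non-oblivious programs, and we construct no pseudorandom generator.

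\subsubsection{Warm up: two passes in different orders}

Let $F=A\wedge B$, where $A$ and $B$ are oblivious read-once programs and $B$ reads $x_1,\dots,x_n$ in this order. Suppose the first $t$ variables have been fixed to a prefix $p$. What remains of $F$ is determined by the state of $B$ and by the restricted function $A(p,\cdot)$. There may be exponentially many such functions, so dynamic programming fails.

Two facts help. First, the functions $A(p,\cdot)$ lie in the unit ball of $L^2$. Any average of vectors in the unit ball is within $1/\sqrt N$ of an average of $N$ of them, and these $N$ can be chosen greedily if inner products are available. Second, inner products \emph{are} available: $A(p,\cdot)$ and $A(p',\cdot)$ read their variables in the same order, so their product is again a read-once program.

This suggests keeping a short list of prefixes. At each step we extend every prefix by one bit in both ways. We then thin the list back to its original length, approximately preserving the sum of the functions $A(p,\cdot)$ attached to each state of $B$. The rest of $B$ is a bounded function, so by Cauchy--Schwarz each step changes the acceptance probability very little.

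\subsubsection{Our approach: removing one read at a time}

The general algorithm has three ingredients.

\begin{enumerate}
\item \emph{Summaries.} Split the input into a prefix $p$ and a suffix $s$. A summary is a function $V(p,s)$ with few values which, together with $s$, determines $F(p,s)$. The summary is allowed to depend on $s$. We show that the error made by thinning a list of prefixes is bounded by a quadratic form in the \emph{collision probabilities} $\Prx_{\bs}[V(p,\bs)=V(p',\bs)]$.

\item \emph{Thinning.} Given estimates of these probabilities, a greedy procedure finds a short list that makes the quadratic form small.

\item \emph{A variable order that makes collisions easier to count.} We sort the variables by the time of their \emph{last} read, and let $V$ be the state of the program just after its last read of a prefix variable. Every suffix variable that is read at all still has a read to come. So a collision is detected by a read-$(k-1)$ program of width $W^2$, and we can recurse.
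\end{enumerate}

The search algorithm of \cite{ST17} keeps a single partial assignment, chosen by a counting algorithm for the same class. Ours keeps polynomially many, chosen by a counting algorithm for a simpler class, and it therefore yields a counting algorithm as well.

For a non-oblivious program the third ingredient breaks down, since the two runs in a collision test may read the suffix in different orders. We cut the program into about $n^\delta$ pieces, each involving few variables, and apply the same argument to the sequence of pieces. The variables of one piece escape the argument at each level of the recursion. We are left with programs that make more reads, but still a constant number, and that have fewer variables by a factor of about $n^\delta$. Repeating this $1/\delta$ times proves Theorem~\ref{thm:general}.

\paragraph{Origins of the ideas.}
The thinning step is not new. It is the greedy form of Maurey's empirical method \cite{Pis81}, and is closely related to kernel herding \cite{CWS10}. Lacoste-Julien, Lindsten and Bach \cite{LLB15} used herding at each step of a particle filter, and alternately merging and reducing a sample is standard in geometric derandomization \cite{CM96}. Induction by Cauchy--Schwarz, with the error squared at each level, is familiar from multiparty communication \cite{BNS92} and from generators for polynomials \cite{Vio09}. The cutting argument is that of \cite{Oko91,BRS93}. Our contribution is to use collision probabilities of the input program as the kernel, and to order the variables so that this kernel can be evaluated by recursion.

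\subsection{Organization of this paper}

Section~\ref{sec:prelim} gives definitions and reduces search to counting. Sections~\ref{sec:collision} and~\ref{sec:thin} develop the general reduction from counting to collision probabilities. Section~\ref{sec:oblivious} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:apps}. Section~\ref{sec:nonoblivious} proves two lemmas about non-oblivious programs, and Section~\ref{sec:done} combines them to prove Theorem~\ref{thm:general}.

\section{Background and setup}\label{sec:prelim}

Boldface letters denote uniformly random strings, and logarithms are to base $2$. For a prefix $p$ we write $F\uhr p$ for the function $F(p,\cdot)$. A \emph{list} may contain repetitions. An \emph{$\eta$-estimate} of a probability is a rational number in $[0,1]$ within $\eta$ of it. Where constant factors in the accuracy do not matter, we assume that an $\eta$-estimate has $O(\log(1/\eta))$ bits, by computing an $(\eta/2)$-estimate and rounding.

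\paragraph{Oblivious programs.}
An \emph{oblivious program} of width $W$ and length $T$ has state set $[W]$, a start state, a set of accepting states, and a sequence of $T$ steps. Each step names a variable $x_i$ and updates the state by a map $[W]\times\zo\to[W]$ applied to the current state and $x_i$. The program is \emph{read-$k$} if each variable is named by at most $k$ steps, so $T\le kn$. Fixing a variable turns its steps into \emph{idle} steps, which apply a map $[W]\to[W]$ and read nothing. We allow idle steps in the programs that our algorithm creates. These programs are never longer than the input program.

\paragraph{General programs.}
A \emph{branching program} is a directed acyclic graph with a start node, an accepting sink and a rejecting sink. Every node other than the two sinks is labelled by a variable and has two outgoing edges, labelled $0$ and $1$. The \emph{size} is the number of nodes, so it is at least $2$. A program \emph{mentions} the variables that label its nodes. Let $r_i(B)$ be the largest number of nodes labelled $x_i$ on a directed path of $B$. The program is \emph{read-$k$} if $r_i(B)\le k$ for all $i$. This is the usual syntactic notion \cite{BRS93}.

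Fixing a variable and bypassing its nodes increases neither the size nor any $r_i$. The conjunction $B\wedge B'$ is computed by running $B'$ after $B$ accepts. Its size is at most the sum of the two sizes, and $r_i(B\wedge B')\le r_i(B)+r_i(B')$.

\paragraph{Search from counting.}
We use the standard bit-by-bit reduction, which is also the starting point of \cite{ST17}.

\begin{observation}\label{obs:search}
The search problem for $F$ with parameter $\eps$ can be solved using $(\eps/4n)$-estimates of the acceptance probabilities of $2n$ restrictions of $F$.
\end{observation}

\begin{proof}
Fix the variables in turn, each time choosing the value with the larger estimate. Each choice lowers the true acceptance probability by at most $\eps/2n$. At the end this probability is at least $\eps/2>0$, so the resulting string is accepted.
\end{proof}

All our classes are closed under restriction, and replacing $\eps$ by $\eps/4n$ does not change the form of any of our bounds. From now on we therefore consider only counting.

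\section{Summaries and the collision lemma}\label{sec:collision}

Fix $F:\zo^n\to\zo$. For $0\le t\le n$ and $p\in\zo^t$, define
\[
g_t(p)=\Ex_{\bs\in\zo^{n-t}}[F(p,\bs)].
\]
Thus $g_0$ is the number we want to estimate, and $g_n=F$.

\begin{definition}[Summary]
A \emph{$W$-valued summary of $F$ at position $t$} is a map $V:\zo^t\times\zo^{n-t}\to[W]\cup\{\bot\}$ such that
\[
F(p,s)=h(V(p,s),s)\qquad\text{for all } p,s,
\]
for some Boolean-valued function $h$ with $h(\bot,s)=0$ for all $s$. Its \emph{collision probability} is
\[
K(p,p')=\Prx_{\bs}\big[V(p,\bs)=V(p',\bs)\ne\bot\big].
\]
\end{definition}

The symbol $\bot$ stands for early rejection and is used only in Section~\ref{sec:nonoblivious}. The next lemma bounds a signed sum of values of $g_t$ by a quantity in which $h$ does not appear.

\begin{lemma}[Collision lemma]\label{lem:collision}
Let $K$ be the collision probability of a $W$-valued summary of $F$ at position $t$. For all $p_1,\dots,p_M\in\zo^t$ and all $c\in\mathbb R^M$,
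\[
\Big(\sum_{a}c_a\,g_t(p_a)\Big)^2\le W\sum_{a,b}c_ac_b\,K(p_a,p_b).
\]
\end{lemma}

\begin{proof}
Fix $s$. For $v\in[W]$ let $m_v$ be the sum of $c_a$ over those $a$ with $V(p_a,s)=v$. By Cauchy--Schwarz,
\begin{align*}
\Big(\sum_a c_aF(p_a,s)\Big)^2
&=\Big(\sum_{v\in[W]}h(v,s)\,m_v\Big)^2
\le W\sum_{v\in[W]}m_v^2\\
&=W\sum_{a,b}c_ac_b\,\mathbf 1\big[V(p_a,s)=V(p_b,s)\ne\bot\big].
\end{align*}
Now average over $s$, and use the fact that the square of a mean is at most the mean of the square.
\end{proof}

\section{Thinning a list of partial assignments}\label{sec:thin}

We will know the collision probabilities only approximately, so the following lemma does not assume that its matrix is positive semidefinite. Let $e_1,\dots,e_M$ be the standard basis of $\mathbb R^M$, and let $u=\frac1M\sum_a e_a$.

\begin{lemma}[Greedy thinning]\label{lem:thin}
Given a rational matrix $A\in[0,1]^{M\times M}$ and an integer $N\ge1$, one can find indices $a_1,\dots,a_N\in[M]$ such that
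\[
c=\frac1N\sum_{j=1}^N e_{a_j}-u
\qquad\text{satisfies}\qquad
c^{\top}Ac\le\frac1N .
\]
The algorithm is deterministic and runs in time polynomial in $N$ and the bit length of $A$.
\end{lemma}

\begin{proof}
Write $Q(z)=z^{\top}Az$ and $d_a=e_a-u$. The vectors $d_a$ sum to zero, so for every $z$,
\[
\frac1M\sum_a Q(z+d_a)=Q(z)+\frac1M\sum_aQ(d_a)=Q(z)+\frac1M\sum_aA_{aa}-Q(u)\le Q(z)+1 .
\]
The last step uses $A_{aa}\le1$ and $Q(u)\ge0$. Start from $z_0=0$. For $j=1,\dots,N$, let $a_j$ minimize $Q(z_{j-1}+d_{a})$ over $a\in[M]$, and put $z_j=z_{j-1}+d_{a_j}$. Then $Q(z_N)\le N$, and $c=z_N/N$ has $Q(c)\le1/N$.
\end{proof}

Combining the two lemmas gives the general reduction. For a list $Z$ of strings in $\zo^t$, write $g_t(Z)$ for the average of $g_t$ over $Z$.

\begin{proposition}[Counting from collision probabilities]\label{prop:reduction}
Let $0\le n'\le n$. Suppose that at each position $t\in[n']$ the function $F$ has a $W$-valued summary with collision probability $K_t$. For $0<\eps\le1/2$ put
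\begin{equation}\label{eq:params}
N=\left\lceil\frac{2n^2W}{\eps^2}\right\rceil,\qquad \eta=\frac{\eps^2}{8n^2W}.
\end{equation}
There is a deterministic algorithm with the following properties.
\begin{enumerate}
\item It requests $\eta$-estimates of at most $4nN^2$ values $K_t(p,p')$. Apart from these requests, it runs in time polynomial in $N$ and the bit length of the answers.
\item It outputs a list $Z$ of $N$ strings in $\zo^{n'}$ with $\big|g_{n'}(Z)-\Ex[F(\bx)]\big|\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_0$ consist of $N$ copies of the empty string, so that $g_0(Z_0)=\Ex[F(\bx)]$. For $t=1,\dots,n'$ do the following.
\begin{enumerate}
\item Extend each member of $Z_{t-1}$ by $0$ and by $1$, obtaining a list $Z_t^+=(p_1,\dots,p_{2N})$.
\item For all $a,b\in[2N]$, obtain an $\eta$-estimate $A_{ab}$ of $K_t(p_a,p_b)$.
\item Apply Lemma~\ref{lem:thin} to $A$, and let $Z_t=(p_{a_1},\dots,p_{a_N})$.
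\end{enumerate}
The output is $Z_{n'}$. The first claim is immediate.

For the second, note that $g_{t-1}(p)=\frac12(g_t(p0)+g_t(p1))$, so $g_t(Z_t^+)=g_{t-1}(Z_{t-1})$. The vector $c$ of Lemma~\ref{lem:thin} satisfies $\sum_ac_ag_t(p_a)=g_t(Z_t)-g_t(Z_t^+)$. It is a difference of two probability vectors, so $\|c\|_1\le2$. By Lemma~\ref{lem:collision},
\[
\big(g_t(Z_t)-g_{t-1}(Z_{t-1})\big)^2
\le W\big(c^{\top}Ac+\eta\|c\|_1^2\big)
\le W\Big(\frac1N+4\eta\Big)\le\frac{\eps^2}{n^2}.
\]
Each of the at most $n$ steps therefore contributes error at most $\eps/n$.
\end{proof}

\section{Oblivious programs}\label{sec:oblivious}

Let $B$ be an oblivious read-$k$ program of width $W$, where $k\ge1$. Let $\last(i)$ be the index of the last step that reads $x_i$, or $0$ if there is no such step. Rename the variables so that
\[
\last(1)\le\last(2)\le\dots\le\last(n).
\]

\begin{lemma}[One read fewer]\label{lem:onefewer}
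At every position $t\in[n]$, the function computed by $B$ has a $W$-valued summary with the following property. Given $p,p'\in\zo^t$, one can construct in polynomial time an oblivious read-$(k-1)$ program of width $W^2$, no longer than $B$, whose acceptance probability is the collision probability $K_t(p,p')$.
\end{lemma}

\begin{proof}
Let $\tau=\last(t)$, and let $V(p,s)$ be the state of $B$ on input $(p,s)$ after $\tau$ steps. The later steps read none of $x_1,\dots,x_t$. The output is therefore determined by $V(p,s)$ and $s$, so $V$ is a summary.

Consider the program with state set $[W]\times[W]$ that runs the first $\tau$ steps of $B$ simultaneously on $(p,s)$ and $(p',s)$, and accepts if the two states are equal at the end. A step of $B$ that reads a prefix variable becomes idle, since $p$ and $p'$ are fixed. A step that reads a suffix variable reads it once and updates both coordinates. The acceptance probability is $K_t(p,p')$.

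It remains to count reads. Let $i>t$, and suppose that $B$ reads $x_i$. Then $\last(i)\ge\tau$. Equality is impossible, because either $\tau=0$ or step $\tau$ reads $x_t$. So at least one read of $x_i$ comes after step $\tau$, and the new program reads $x_i$ at most $k-1$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm is recursive. A read-$0$ program computes a constant, which we return.

For $k\ge1$, rename the variables as above and run Proposition~\ref{prop:reduction} with $n'=n$ and the summaries of Lemma~\ref{lem:onefewer}. Answer each request by a recursive call, with accuracy $\eta$, on the corresponding read-$(k-1)$ program. We regard that program as a function of $n$ variables, some of them unused. The result is a list $Z$ of $N$ complete inputs, and we return the fraction of them that $B$ accepts. This fraction is $g_n(Z)$, so by induction on $k$ it is an $\eps$-estimate.

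We now bound the running time. A call at depth $j$ of the recursion has a read-$(k-j)$ program of width $W_j=W^{2^j}$. Its accuracy is $\eps_j$, where $\eps_0=\eps$ and, by \eqref{eq:params},
\[
\eps_{j+1}=\frac{\eps_j^2}{8n^2W_j}.
\]
Put $Y_j=8n^2/\eps_j$. Then $Y_{j+1}=W_jY_j^2$, and so
\begin{equation}\label{eq:Y}
Y_k=\Big(\frac{8n^2}{\eps}\Big)^{2^k}W^{k2^{k-1}}.
\end{equation}
At depth $j<k$ the list length is $N_j=\lceil2n^2W_j/\eps_j^2\rceil\le Y_{j+1}$. A call at that depth makes at most $4nN_j^2\le Y_{j+1}^3$ recursive calls. Since $Y_{j+1}\ge Y_j^2$, the number of calls at any one depth is at most $(Y_1Y_2\cdots Y_k)^3\le Y_k^6$.

Every program that arises has length at most $kn$ and width at most $Y_k^2$. Every estimate is a fraction with denominator at most $Y_k$. Each call therefore does $\poly(k,Y_k)$ work of its own. By \eqref{eq:Y}, the total time is $(nW^k/\eps)^{O(2^k)}$.
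\end{proof}

The list produced at the top level has only $O(n^2W/\eps^2)$ members, regardless of $k$. The dependence on $k$ comes entirely from the cost of finding it.

\subsection{Applying Theorem~\ref{thm:main}: formulas and longer programs}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(1) The formula has $m\le kn$ leaves. Evaluate it depth first, always starting with the subformula that has more leaves. A bit is held in storage only while its sibling, which has at most half the leaves of their parent, is being evaluated. So at most $1+\log m$ bits are stored at any time. The leaves are visited once each, in a fixed order. This gives an oblivious read-$k$ program of width at most $2m$.

(2) Run the $k$ programs one after another and remember their outputs. This is an oblivious read-$k$ program of width at most $2^kW$.

(3) Assume $n\ge4$ and let $k=\lfloor\frac12\log n\rfloor$. At most $T/k$ variables are read more than $k$ times. For each assignment to these variables, apply Theorem~\ref{thm:main} to the restricted program, after composing its idle steps with their neighbours. Return the average of the estimates.
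\end{proof}

\section{Non-oblivious programs}\label{sec:nonoblivious}

We now work with conjunctions of branching programs, each of which involves few variables.

\begin{definition}
An \emph{$(r,\ell,q)$-conjunction} consists of branching programs $B_1,\dots,B_m$, called \emph{pieces}, and a set $E$ of at most $q$ \emph{exceptional} variables, such that
\begin{enumerate}
\item each piece mentions at most $\ell$ variables, and
\item each variable outside $E$ is mentioned by at most $r$ pieces.
\end{enumerate}
It computes $B_1\wedge\dots\wedge B_m$. Its \emph{size} is the total size of the pieces, and its \emph{read number} is $\max_i\sum_jr_i(B_j)$.
\end{definition}

A nonempty conjunction of size $S$ and read number $\kappa$ is computed by a single read-$\kappa$ program of size at most $S$. The empty conjunction is the constant $1$.

\subsection{Cutting a program into pieces}

The following is a version of the decomposition in \cite{Oko91,BRS93}. We include a proof because we need the terms to have disjoint sets of accepted inputs.

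\begin{lemma}[Cutting]\label{lem:cut}
Let $B$ be a read-$k$ program of size $S$ over $\zo^n$, and let $\ell\ge1$ be an integer. Put $M=(2S+1)^{\lfloor kn/\ell\rfloor}$. In time $M\cdot\poly(k,n,S)$ one can construct at most $M$ functions $F_\alpha$ such that
\[
B(x)=\sum_\alpha F_\alpha(x)\qquad\text{for all }x .
\]
Each $F_\alpha$ is a $(k,\ell,0)$-conjunction of size at most $5S$ and read number at most $k$.
\end{lemma}

\begin{proof}
For a node $v$ reachable from a node $u$, let $U(u,v)$ be the set of nodes that lie on a directed path from $u$ to $v$. Let $X(u,v)$ be the set of variables labelling the nodes of $U(u,v)\setminus\{v\}$. Then $X(u,u)=\emptyset$, and $X(u,v)$ can only grow as $v$ moves forward along a path.

Let $B_{u,v}$ be the program on $U(u,v)$ that starts at $u$, has $v$ as its accepting sink, and sends every edge leaving $U(u,v)$ from another node to a new rejecting sink. It mentions exactly the variables in $X(u,v)$. It accepts $x$ if and only if the computation of $B$ on $x$, started at $u$, reaches $v$.

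A \emph{trace} is a sequence $\alpha=(u_1,v_1,f_1,u_2,v_2,f_2,\dots,u_m,v_m)$ in which $u_1$ is the start node, $v_m$ is the accepting sink, $v_j$ is reachable from $u_j$, and $f_j$ is an edge from $v_j$ to $u_{j+1}$, subject to
\[
|X(u_j,v_j)|\le\ell\quad(j\le m),\qquad |X(u_j,u_{j+1})|>\ell\quad(j<m).
\]
Let $F_\alpha$ be the conjunction of the programs $B_{u_j,v_j}$ and of the three-node programs that test whether the input selects the edge $f_j$ at $v_j$. Each piece mentions at most $\ell$ variables.

\emph{The identity.} We have $F_\alpha(x)=1$ exactly when the computation path of $x$ contains the nodes and edges of $\alpha$. In that case $B(x)=1$. Conversely, let $x$ be accepted. In any trace contained in its path, $v_j$ must be the last node $v$ of the path with $|X(u_j,v)|\le\ell$, by the monotonicity of $X(u_j,\cdot)$. This rule determines $v_1,f_1,u_2,\dots$ in turn, and it does produce a trace. So the path contains exactly one trace.

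\emph{The number of traces.} Fix a variable $x_i$. For each $j<m$ with $x_i\in X(u_j,u_{j+1})$, choose a path from $u_j$ to $u_{j+1}$ that meets $x_i$ before its endpoint. For the other $j<m$, choose any path from $u_j$ to $u_{j+1}$. These paths concatenate to a directed path of $B$. Hence $x_i$ lies in at most $k$ of the sets $X(u_j,u_{j+1})$, which gives $(m-1)\ell\le kn$. A trace is determined by its edges $f_1,\dots,f_{m-1}$, and $B$ has at most $2S$ edges. There are thus at most $M$ traces, and they can be enumerated in the stated time.

\emph{Read number and size.} The labelled nodes of any directed path in $B_{u_j,v_j}$ lie on a single path of $B$ from $u_j$ to $v_j$, and none of them is $v_j$. Joining such paths by the edges $f_j$ gives a directed path of $B$. So the read number of $F_\alpha$ is at most $k$, and in particular each variable is mentioned by at most $k$ pieces. Since $B$ is acyclic, the sets $U(u_j,v_j)$ are disjoint and $m\le S$. The size is therefore at most $S+m+3(m-1)\le5S$.
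\end{proof}

\subsection{Reducing the number of variables}

The next lemma applies the argument of Section~\ref{sec:oblivious} to pieces in place of steps. Two restricted copies of a piece may read their variables in different orders, but together they still mention only the variables of that piece.

\begin{lemma}[Shrinking]\label{lem:shrink}
Fix $r\ge0$. There is a deterministic oracle algorithm which, given an $(r,\ell,q)$-conjunction $F$ over $\zo^n$ of size $S$ and read number at most $\kappa$, outputs an $\eps$-estimate of $\Ex[F(\bx)]$ in time $(nS/\eps)^{O_r(1)}$. Each oracle query asks for an estimate, with accuracy no smaller than $(\eps/n)^{O_r(1)}$, of the acceptance probability of a branching program that
\begin{enumerate}
\item is read-$2^r\kappa$,
\item has size at most $2^rS$, and
\item mentions at most $q+r\ell$ variables.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $r$; empty conjunctions are evaluated directly. If $r=0$ then $F$ mentions only exceptional variables, and one query suffices.

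Let $r\ge1$. Define $\last(i)$ to be the largest $j$ such that $B_j$ mentions $x_i$, or $0$ if there is none. Rename the variables so that the non-exceptional ones are $x_1,\dots,x_{n'}$, with $\last(1)\le\dots\le\last(n')$. The exceptional variables come after them.

Fix $t\in[n']$ and let $\tau=\last(t)$. Define $V(p,s)=1$ if $B_1,\dots,B_\tau$ all accept $(p,s)$, and $V(p,s)=\bot$ otherwise. The pieces $B_{\tau+1},\dots,B_m$ mention none of $x_1,\dots,x_t$, so $V$ is a $1$-valued summary of $F$. Its collision probability $K_t(p,p')$ is the acceptance probability of the conjunction $F'$ with pieces
\[
B'_j=(B_j\uhr p)\wedge(B_j\uhr p'),\qquad j=1,\dots,\tau .
\]
If $\tau=0$ this probability is $1$. Otherwise, let the exceptional set $E'$ of $F'$ consist of $E$ and all variables mentioned by $B_\tau$.

We claim that $F'$ is an $(r-1,\ell,q+\ell)$-conjunction. Each $B_j'$ mentions only variables that $B_j$ mentions, and $|E'|\le q+\ell$. Suppose $x_i\notin E'$ is mentioned by $F'$. Then $t<i\le n'$, so $\last(i)\ge\tau$. Since $B_\tau$ does not mention $x_i$, in fact $\last(i)>\tau$. Hence $x_i$ is mentioned by at most $r-1$ of the pieces $B'_j$, as claimed. Also, $F'$ has size at most $2S$ and read number at most $2\kappa$.

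Now run Proposition~\ref{prop:reduction} with $W=1$, this value of $n'$, and accuracy $\eps/2$. It makes $\poly(n/\eps)$ requests with accuracy $\eps^2/(32n^2)$, and we answer each by applying the induction hypothesis to the corresponding $F'$. The resulting queries are read-$(2^{r-1}\cdot2\kappa)$, have size at most $2^{r-1}\cdot2S$, and mention at most $(q+\ell)+(r-1)\ell$ variables, as required.

We obtain a list $Z$ of assignments to the non-exceptional variables such that $g_{n'}(Z)$ is within $\eps/2$ of $\Ex[F(\bx)]$. For each $p\in Z$, the value $g_{n'}(p)$ is the acceptance probability of $F\uhr p$. This is a read-$\kappa$ program of size at most $S$ that mentions at most $q$ variables. We query the oracle for an $(\eps/2)$-estimate of each of these values and return the average. The recursion has depth $r$, and each level changes the running time and the accuracy only polynomially.
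\end{proof}

\section{Putting the pieces together: the algorithm for general programs}\label{sec:done}

Theorem~\ref{thm:general} follows from the next statement. It is proved for all $k$ simultaneously, because the number of reads grows during the induction.

\begin{proposition}\label{prop:scales}
For all integers $D,k\ge1$ there are a constant $C=C(D,k)$ and a deterministic algorithm with the following guarantee. Given an integer $L\ge2$, an accuracy $\eps$, and a read-$k$ program of size $S$ over $n\le L^D$ variables, it outputs an $\eps$-estimate of the acceptance probability in time $(S^L/\eps)^C$.
\end{proposition}

\begin{proof}
We use induction on $D$. Put $\Lambda=S^L/\eps$. All implied constants may depend on $D$ and $k$. Since $S\ge2$, we have $n\le L^D\le\Lambda^{O(1)}$.

If $D=1$, we enumerate all $2^n\le S^L$ inputs. We also enumerate all inputs if $L<k$, since then $n$ is bounded by a constant.

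Otherwise $D\ge2$ and $L\ge k$. Let
\[
\ell=\lfloor L^{D-1}/k\rfloor,\qquad\text{so that}\qquad \ell\ge1,\qquad k\ell\le L^{D-1},\qquad \frac{kn}{\ell}\le2k^2L .
\]
Lemma~\ref{lem:cut} writes the program as a sum of at most $M\le(2S+1)^{2k^2L}\le\Lambda^{O(1)}$ terms. Each is a $(k,\ell,0)$-conjunction of size at most $5S$ and read number at most $k$. We estimate the acceptance probability of each term to within $\eps/M$ using Lemma~\ref{lem:shrink}. The sum of these estimates, truncated to $[0,1]$, is an $\eps$-estimate for the program.

This takes time $\Lambda^{O(1)}$ and makes at most $\Lambda^{O(1)}$ oracle queries. Each query concerns a read-$(k2^k)$ program of size at most $5\cdot2^kS$ on at most $k\ell\le L^{D-1}$ variables, with accuracy $\eps'\ge\Lambda^{-O(1)}$. By the induction hypothesis for $D-1$ and $k2^k$, with the same $L$, the query can be answered in time
\[
\left(\frac{(5\cdot2^kS)^L}{\eps'}\right)^{C(D-1,\,k2^k)}\le\Lambda^{O(1)} .
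\]
The total time is therefore $\Lambda^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Proposition~\ref{prop:scales} with $D=\lceil1/\delta\rceil$ and $L=\max\{2,\lceil n^{1/D}\rceil\}$. Then $n\le L^D$ and $L\le2n^\delta$, which gives the claimed bound for counting. Search follows from Observation~\ref{obs:search}.
\end{proof}

\begin{thebibliography}{GKM+11}

\bibitem[BNS92]{BNS92}
L.~Babai, N.~Nisan, and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs.
\emph{Journal of Computer and System Sciences}, 45(2), 1992.

\bibitem[BPW12]{BPW12}
A.~Bogdanov, P.~Papakonstantinou, and A.~Wan.
Pseudorandomness for linear length branching programs and stack machines.
In \emph{RANDOM}, 2012.

\bibitem[BRS93]{BRS93}
A.~Borodin, A.~Razborov, and R.~Smolensky.
On lower bounds for read-$k$-times branching programs.
\emph{Computational Complexity}, 3, 1993.

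\bibitem[CHW26]{CHW26}
K.~Cheng, S.~Huang, and R.~Wu.
Simulating space bounded read-$k$ PTMs with space bounded read-once PTMs.
arXiv:2611.17690, 2026.

\bibitem[CM96]{CM96}
B.~Chazelle and J.~Matou\v{s}ek.
On linear-time deterministic algorithms for optimization problems in fixed dimension.
\emph{Journal of Algorithms}, 21(3), 1996.

\bibitem[CWS10]{CWS10}
Y.~Chen, M.~Welling, and A.~Smola.
Super-samples from kernel herding.
In \emph{UAI}, 2010. arXiv:1203.3472.

\bibitem[FK18]{FK18}
M.~Forbes and Z.~Kelley.
Pseudorandom generators for read-once branching programs, in any order.
In \emph{FOCS}, 2018.

\bibitem[GKM+11]{GKM+11}
P.~Gopalan, A.~Klivans, R.~Meka, D.~\v{S}tefankovi\v{c}, S.~Vempala, and E.~Vigoda.
An FPTAS for \#knapsack and related counting problems.
In \emph{FOCS}, 2011.

\bibitem[GMR13]{GMR13}
P.~Gopalan, R.~Meka, and O.~Reingold.
DNF sparsification and a faster deterministic counting algorithm.
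\emph{Computational Complexity}, 22(2), 2013.

\bibitem[GV20]{GV20}
R.~Gurjar and B.~L. Volk.
Pseudorandom bits for oblivious branching programs.
\emph{ACM Transactions on Computation Theory}, 12(2), 2020. arXiv:1708.02054.

\bibitem[IMZ12]{IMZ12}
R.~Impagliazzo, R.~Meka, and D.~Zuckerman.
Pseudorandomness from shrinkage.
In \emph{FOCS}, 2012.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson.
Pseudorandomness for network algorithms.
In \emph{STOC}, 1994.

\bibitem[LLB15]{LLB15}
S.~Lacoste-Julien, F.~Lindsten, and F.~Bach.
Sequential kernel herding: Frank--Wolfe optimization for particle filtering.
In \emph{AISTATS}, 2015.

\bibitem[Nis92]{Nis92}
N.~Nisan.
Pseudorandom generators for space-bounded computation.
\emph{Combinatorica}, 12(4), 1992.

\bibitem[NST17]{NST17}
A.~Nagao, K.~Seto, and J.~Teruyama.
Satisfiability algorithm for syntactic read-$k$-times branching programs.
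In \emph{ISAAC}, 2017.

\bibitem[Oko91]{Oko91}
E.~A. Okol'nishnikova.
Lower bounds on the complexity of realization of characteristic functions of binary codes by branching programs (in Russian).
\emph{Metody Diskretnogo Analiza}, 51, 1991.

\bibitem[Pis81]{Pis81}
G.~Pisier.
Remarques sur un r\'esultat non publi\'e de B.~Maurey.
\emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[ST17]{ST17}
R.~A. Servedio and L.-Y. Tan.
Deterministic search for CNF satisfying assignments in almost polynomial time.
In \emph{FOCS}, 2017.

\bibitem[Vio09]{Vio09}
E.~Viola.
The sum of $d$ small-bias generators fools polynomials of degree $d$.
\emph{Computational Complexity}, 18(2), 2009.

\end{thebibliography}

\end{document}
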